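\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={160mm,230mm},centering]{geometry}
\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}
\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}\def\ZZ{{\mathbb Z}}\def\NN{{\mathbb N}}\def\RR{{\mathbb R}}
\def\cO{{\mathcal O}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}\def\cK{{\mathcal K}}\def\cA{{\mathcal A}}\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}\def\cB{{\mathcal B}}\def\ft{{\mathfrak t}}
\def\wt{{\rm wt}}\def\sing{{\rm sing}}\def\veps{{\varepsilon}}

\begin{document}
\title{Semistable reduction for proper morphisms of complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

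\begin{abstract}
We prove that every proper surjective morphism of complex analytic varieties becomes toroidal after projective modifications of its source and target, over a neighborhood of any compact subset of the target. No projectivity or K\"ahler assumption is made, and a smooth general fiber is not modified. We deduce semistable reduction over an orbifold modification of the base, and over an ordinary alteration when the base is Stein or Moishezon. An example shows that orbifolds cannot be avoided in general. This extends the theorems of Abramovich--Karu, Adiprasito--Liu--Temkin and Enokizono--Hashizume from projective morphisms to all proper ones.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{Motivation and main results}
Resolving a morphism means modifying its source and target until it is given by monomials in local coordinates. Over a curve this follows from Hironaka's theorem, and a finite base change then yields a semistable family \cite{KKMS}. Over a base of higher dimension, Abramovich and Karu \cite{AK} proved that any dominant morphism of complex algebraic varieties can be made toroidal. Their proof fibers the morphism by curves. A family of non-algebraic tori or K3 surfaces may have no curves in its very general fiber, and the corresponding statement for proper holomorphic maps has remained open, even for compact K\"ahler manifolds. The aim of this paper is to prove it.

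Let $X$ and $B$ be complex manifolds with simple normal crossings (snc) divisors $D$ and $\Delta$. A morphism $f\colon(X,D)\to(B,\Delta)$ is {\em toroidal}, or {\em log smooth}, if $f^{-1}(\Delta)\subseteq D$ and the map $T_X(-\log D)\to f^*T_B(-\log\Delta)$ is surjective.

\begin{theor}\label{toroidalth}
Let $f\colon X\to B$ be a proper surjective morphism of irreducible reduced complex spaces, $Z\subsetneq X$ a closed analytic subset and $K\subseteq B$ a compact subset. After shrinking $B$ around $K$, there exist projective modifications $\pi\colon X'\to X$ and $\nu\colon B'\to B$ with smooth sources, snc divisors $D'\subset X'$ and $\Delta'\subset B'$, and a morphism $f'\colon X'\to B'$ with $\nu\circ f'=f\circ\pi$, such that:

(i) The morphism $f'\colon(X',D')\to(B',\Delta')$ is toroidal.

(ii) $D'=\pi^{-1}(Z\cup X_\sing)\cup f'^{-1}(\Delta')$.

(iii) The maps $\pi$ and $\nu$ restrict to open embeddings on $X'\setminus D'$ and $B'\setminus\Delta'$.
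\end{theor}

If $B$ is compact, then no shrinking is needed. If $X$ is a compact K\"ahler manifold, then so is $X'$, because $\pi$ is projective. If $X$ is smooth and $Z$ is empty, then $f$ and $f'$ have the same general fibers.

A toroidal morphism is {\em semistable} if in suitable local coordinates, adapted to the two divisors, it is given by $b_j=\prod_{i\in I_j}x_i$ with pairwise disjoint non-empty sets $I_j$. For orbifolds the condition is imposed on \'etale charts.

\begin{theor}\label{semistableth}
Keep the notation of Theorem~\ref{toroidalth}. After a further shrinking of $B$ around $K$ the following holds.

(i) There exist an orbifold $\cB$ with a proper morphism $\cB\to B'$, which is an isomorphism over $B'\setminus\Delta'$ and has projective coarse space over $B'$, and an orbifold $\cX$ with a projective morphism $\cX\to X'\times_{B'}\cB$, such that $\cX\to X'$ is an isomorphism over $X'\setminus D'$ and $\cX\to\cB$ is semistable.

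(ii) Assume that $B$ is Stein, or compact and Moishezon. Then there exist a projective alteration $B_1\to B$ and a projective modification $X_1$ of the main part of $X\times_BB_1$, such that $X_1$ and $B_1$ are manifolds and $X_1\to B_1$ is semistable.
\end{theor}

The main part is the union of the components that dominate components of $B_1$. Assertion (ii) is false for general compact $B$, see Example~\ref{noalteration}.

\subsubsection{Comparison to earlier results}
For algebraic varieties, toroidalization is due to Abramovich and Karu \cite{AK}, and semistable reduction to Adiprasito, Liu and Temkin \cite{ALT}. Enokizono and Hashizume \cite{EH} extended these theorems to {\em projective} morphisms of complex spaces, again through families of curves. For morphisms from compact complex manifolds to projective ones, Jiang \cite[Theorem~4.11]{Jiang} obtained semistable reduction in codimension one. Fujino and Takayama \cite{FT} study direct images under K\"ahler morphisms that are assumed to be weakly semistable. Local monomialization of analytic maps was proved by Cutkosky \cite{Cut} and by Belotto da Silva and Bierstone \cite{BB}. It uses local blowings up and does not produce a proper model.

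Abramovich, Temkin and W{\l}odarczyk \cite{ATW-rel} gave an algorithm for resolving morphisms which does not use curves. It has to modify the base repeatedly, and the existence of these modifications rests on their monomialization theorem. They point out that the algorithm makes sense for analytic spaces, but that its success there amounts to an analytic version of that theorem. They also announce a canonical choice of the base modification for proper morphisms.

\subsubsection{Comparison to foliated principalization}
The closest precedent for the first half of our proof is the work of Abramovich, Belotto da Silva, Temkin and W{\l}odarczyk \cite{ABTW}. They show, in the analytic category too, that the foliation by the fibers of $f$ can be made monomial on an orbifold modification of $X$. The base is not modified and the morphism does not become toroidal. For instance, the foliation is zero when $f$ is generically finite. Section~\ref{toralsec} proves a variant of their result, by a simplified form of their method. The main new point of this paper is that, for a proper morphism, one further modification of the base turns such a model into a toroidal one.

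\subsection{The methods}

\subsubsection{Lifting vector fields}
A morphism is toroidal exactly when logarithmic vector fields on the base lift locally to logarithmic vector fields on the source. The lifting condition makes sense for a singular source. It descends to finite quotients by averaging, and it ascends to the canonical resolution, as in \cite[\S4]{GKK}. So it suffices to achieve it on a normal orbispace, and no destackification is needed.

\subsubsection{Canonical centers}
We first find a model on which the fibers are swept out by local actions of tori. For this we resolve the graph of $f$ in $X\times B$, using only derivations along $X$. The algorithm is a relative form of the weighted resolution of \cite{ATW-w} and \cite{McQ}. Its centers consist of weighted coordinates and an invariant part, as in \cite{Quek}, \cite{ATW-rel} and \cite{ABTW}, and we compute on extended Rees algebras, as in \cite{Wlo-cob}. We do not try to make the invariant part monomial, so the ambient space becomes singular, but the base is left alone. A center is certified to be canonical by finitely many identities which persist on a neighborhood and on the blowing up. A certificate of this kind, in terms of Tschirnhaus coordinates, is used in \cite{Tem}, and the arithmetic condition on the weights that gives termination is the one of \cite[\S2.1]{Tem}.

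\subsubsection{Modifying the base}
Next we flatten the model and make its discriminant snc. The local torus quotients then become finite over the base and unramified outside the discriminant. Hence they are $\QQ$-factorial, and this provides eigenfunctions whose zeros and poles lie on the boundary. Their logarithmic differentials give the required lifts. This is close to the description of torus actions by divisors on a quotient, see \cite{AH}.

\subsubsection{Overview of the paper}
Section~\ref{toralsec} constructs canonical centers for toral sheaves of vector fields and produces the intermediate model, see Theorem~\ref{toralmodel}. In Section~\ref{basesec} we prove the lifting result, Proposition~\ref{liftprop}, and deduce the main theorems.

\subsection{Conventions}\label{convsec}
An {\em orbispace} is a reduced separated complex analytic Deligne--Mumford stack with generically trivial stabilizers, and an {\em orbifold} is a smooth orbispace. Local statements about them refer to \'etale charts. A vector field is a derivation of the structure sheaf, and it is {\em tangent} to an analytic subset if it preserves its reduced ideal. We shrink $B$ around $K$ freely, replacing all spaces over $B$ by their restrictions. In particular, compositions of projective morphisms are projective. The following results will be used.

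(R) {\em Resolution} \cite{BM}, \cite{Wlo-an}. Let $X$ be a reduced complex space and $D\supseteq X_\sing$ a nowhere dense closed analytic subset. Over any relatively compact open subset there is a finite sequence of blowings up $X'\to X$, with centers over $D$, such that $X'$ is smooth and the preimage $D'$ of $D$ is an snc divisor. The centers are compatible with local isomorphisms of the pair $(X,D)$. Consequently, the flow of a local vector field tangent to $D$ preserves each center in turn, and the field lifts to a section of $T_{X'}(-\log D')$.

(F) {\em Flattening} \cite{Hir}. For a proper morphism $X\to B$ of reduced complex spaces there is, over any relatively compact open subset of $B$, a projective modification of $B$ over which the strict transform of $X$ is flat.

(Q) {\em Quotients} \cite{Snow}, \cite{HMP}. Let a complex torus $T=(\CC^*)^e$ act on a normal Stein space $U$. There is a surjective invariant morphism $q\colon U\to W$ to a normal Stein space with $\cO_W=(q_*\cO_U)^T$. Each fiber of $q$ contains a unique closed orbit and is connected. Invariant closed analytic subsets have closed analytic images. Any invariant neighborhood of a fixed point contains a {\em saturated} one, that is, the preimage of an open subset of $W$.

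\section{Toral models}\label{toralsec}

\subsection{Toral sheaves}
A {\em diagonal field} on $\CC^r$ is a vector field $\sum_j\lambda_jx_j\partial_{x_j}$ with all $\lambda_j\in\QQ$.

\begin{defin}
A coherent sheaf $\cF$ of vector fields on an orbispace $Y$ is {\em toral} if every point has a chart of the following form. The space $Y$ is open in $V\times\CC^n$, where $V$ is a reduced locally closed analytic subspace of some $\CC^r$, and $\cF$ is generated by $\partial_{t_1},\dots,\partial_{t_n}$ and a $\QQ$-vector space $\ft$ of diagonal fields tangent to $V$. Here $t_1,\dots,t_n$ are the coordinates of $\CC^n$. The chart is {\em centered} at $y$ if $y$ is the origin of $\CC^r\times\CC^n$.
\end{defin}

\subsubsection{Invariant ideals}
We will often use the following standard fact.

\begin{lem}\label{invlem}
Let $I$ be an ideal of the ring of convergent series $\CC\{x,z\}$, where $x$ and $z$ are tuples. If $I$ is stable under all $\partial_{z_i}$ and under a space $\ft$ of diagonal fields in $x$, then $I$ is generated by $\ft$-eigenfunctions in $\CC\{x\}$.
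\end{lem}
\begin{proof}
All ideals are closed in the adic topology of the maximal ideal. For $h\in I$ we have $h|_{z=0}=\sum_\beta(-z)^\beta\partial_z^\beta h/\beta!\in I$. Applying this to the derivatives of $h$, we see that all Taylor coefficients of $h$ with respect to $z$ lie in $I$. The $\ft$-eigencomponents of such a coefficient converge, and they are adic limits of polynomials in $\ft$ applied to it. So they lie in $I$ as well, and $h$ lies in the ideal they generate.
\end{proof}

\subsubsection{Independent functions}
We call functions $t_1,\dots,t_k$ {\em independent} if there are $\partial_1,\dots,\partial_k\in\cF$ with $\partial_it_j=\delta_{ij}$. In this case $\cF^t$ denotes the subsheaf of fields that kill all $t_i$. Every $\xi\in\cF$ decomposes as
\begin{equation}\label{decomp}
\xi=\sum_{i=1}^k\xi(t_i)\partial_i+\xi_0,\qquad \xi_0\in\cF^t.
\end{equation}

\begin{lem}\label{chartlem}
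Let $\cF$ be toral and $y\in Y$.

(i) There is a chart centered at $y$.

(ii) Given such a chart, any independent functions vanishing at $y$ are part of the coordinates $t_1,\dots,t_n$ of a centered chart with the same projection to $V$ and the same $\ft$.
\end{lem}
\begin{proof}
(i) Let $J$ be the set of indices with $x_j(y)\neq0$, and let $\ft'\subseteq\ft$ consist of the fields with $\lambda_j=0$ for $j\in J$. Let $\xi_1,\dots,\xi_p$ be a basis of a complement to $\ft'$. Replace the $x_j$, $j\in J$, by linear combinations of the functions $\log(x_j/x_j(y))$, chosen so that $p$ of them satisfy $\xi_iz_l=\delta_{il}$ and the others are killed by $\ft$. For $j\notin J$ replace $x_j$ by $x_j\exp(-\sum_i\lambda_{ij}z_i)$, where $\xi_ix_j=\lambda_{ij}x_j$. In the new coordinates $\xi_i=\partial_{z_i}$ and $\ft'$ is still diagonal. By Lemma~\ref{invlem}, $V=V'\times\CC^p$ near $y$, with $\ft'$ tangent to $V'$.

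(ii) The fields of $\ft$ vanish at $y$. Hence the given functions have independent differentials along the fiber of $Y\to V$, and they extend to a system of relative coordinates. The sheaf $\cF$ consists of the derivations whose restriction to $\cO_V$ is an $\cO_Y$-combination of elements of $\ft$. This description does not depend on the relative coordinates.
\end{proof}

\subsection{Canonical centers}
Fix an orbispace $Y$ with a toral sheaf $\cF$ and a coherent ideal $\cI$.

\subsubsection{Centers}
A {\em filtration} is a decreasing family of ideals $\cK=(\cK_a)_{a\in\QQ}$ such that $\cK_a\cK_b\subseteq\cK_{a+b}$ and $\cK_a=\cO$ for $a\le0$. A vector field $\xi$ has {\em order $\le c$} if $\xi\cK_a\subseteq\cK_{a-c}$ for all $a$.

\begin{defin}
A {\em center} at $y\in Y$ is a filtration $\cK$ of $\cO_y$, with $\cK_a\subseteq m_y$ for $a>0$, together with rational {\em weights} $w_1\ge\dots\ge w_k>0$. It is required to possess {\em coordinates} $t_1,\dots,t_k$ such that:

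(C1) The functions $t_1,\dots,t_k$ are independent and $t_i\in\cK_{w_i}$.

(C2) If $\xi\in\cF_y$, $c\ge0$ and $\xi t_i\in\cK_{w_i-c}$ for all $i$, then $\xi$ has order $\le c$.

The center is {\em $\cI$-admissible} if $\cI_y\subseteq\cK_1$.
\end{defin}

We allow $k=0$, set $w_i=0$ for $i>k$, and compare the vectors $w=(w_1,w_2,\dots)$ lexicographically. In view of \eqref{decomp}, condition (C2) is equivalent to saying that each $\partial_i$ has order $\le w_i$ and all fields in $\cF^t$ have order $\le0$.

\begin{lem}\label{exchange}
Let $\cK$ be a center with coordinates $t$ and weights $w$, and let $1\le j\le k+1$. Assume that $\tau\in\cK_c$, where $c>0$ and $c\ge w_j$, and that some $\xi\in\cF_y$ kills $t_1,\dots,t_{j-1}$ and satisfies $\xi\tau=1$. Then $w_j=c$, and $\cK$ has a system of coordinates that begins with $t_1,\dots,t_{j-1},\tau$.
\end{lem}
\begin{proof}
Decompose $\xi$ by \eqref{decomp}. Since $\xi_0\tau\in\cK_c\subseteq m_y$, the function $\partial_l\tau$ is a unit for some $l$ with $j\le l\le k$. It lies in $\cK_{c-w_l}$, so $w_l\ge c$ and hence $w_l=w_j=c$. Renumbering, we can assume that $l=j$. Replacing $t_j$ by $\tau$ preserves (C1).

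To check (C2), let $\eta\in\cF_y$ and $a\ge0$ satisfy $\eta t_i\in\cK_{w_i-a}$ for $i\neq j$ and $\eta\tau\in\cK_{w_j-a}$. The field $\eta'=\eta-\eta(t_j)\partial_j$ has order $\le a$, by (C2) for the old coordinates. Therefore $\eta(t_j)\partial_j\tau=\eta\tau-\eta'\tau\in\cK_{w_j-a}$. Thus $\eta t_j\in\cK_{w_j-a}$, and $\eta$ has order $\le a$.
\end{proof}

\subsubsection{Flags}\label{flagsec}
A {\em flag} for $\cI$ on an open set $U$ consists of independent functions $t_1,\dots,t_k$ on $U$ and rational weights $w_1\ge\dots\ge w_k>0$, such that for every $j$ there is an identity
\begin{equation}\label{flag}
t_j=\xi_1\cdots\xi_ph,\qquad h\in\cI(U),\quad\xi_\mu\in\cF(U),\quad p\ge0,
\end{equation}
with the following property. Each $\xi_\mu$ is assigned a weight $c_\mu\in\{w_1,\dots,w_j\}$, it kills all $t_i$ with $w_i>c_\mu$, and $c_1+\dots+c_p=1-w_j$.

Given a flag, fix dual fields $\partial_i$. Give $\partial_i$ the weight $w_i$, and give the sections of $\cF^t$ the weight $0$. For $0\le c<1$, let $\cI^{(c)}$ be the ideal generated by applying to $\cI$ all words in these fields of total weight at most $c$. It is an increasing union of coherent ideals, so it is coherent, and only finitely many different $\cI^{(c)}$ occur. Let $\cJ$ be the filtration generated by the $t_i$ in degree $w_i$ and the $\cI^{(c)}$ in degree $1-c$. Let $V(\cJ)$ be the common zero set of these generators.

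By the Leibniz rule, $\partial_i$ has order $\le w_i$ and $\cF^t$ has order $\le0$ with respect to $\cJ$. Hence $\cJ$ is an $\cI$-admissible center with weights $w$ at every point of $V(\cJ)$.

\begin{lem}\label{compare}
Let $(t,w)$ be a flag on $U$, and let $\cK$ be an $\cI$-admissible center with weights $v$ at a point $y\in U$. Then $v\ge w$. If $v=w$, then $\cJ_y\subseteq\cK$, and in particular $y\in V(\cJ)$.
\end{lem}
\begin{proof}
Assume that $v\le w$. We show by induction on $j\le k$ that $v_j=w_j$ and that $\cK$ has coordinates beginning with $t_1,\dots,t_j$. Suppose that this holds for $j-1$. Then $v_j\le w_j$. Each field $\xi_\mu$ in \eqref{flag} kills all coordinates of $\cK$ of weight greater than $c_\mu$, so it has order $\le c_\mu$ by (C2). Since $h\in\cK_1$, we obtain $t_j\in\cK_{w_j}$. Lemma~\ref{exchange}, applied with $\tau=t_j$ and $\xi=\partial_j$, completes the step.

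Now $v\le w$ forces $v_{k+1}=0$. Thus $v=w$, and $t_1,\dots,t_k$ are coordinates of $\cK$. Applying (C2) to the $\partial_i$ and to $\cF^t$ gives $\cI^{(c)}_y\subseteq\cK_{1-c}$.
\end{proof}

\subsubsection{Existence of flags}
The weights of the flag at a point are computed on the leaf through it.

\begin{lem}\label{existflag}
Every $y\in V(\cI)$ has a neighborhood with a flag such that $y\in V(\cJ)$.
\end{lem}
\begin{proof}
Take a centered chart $V\times\CC^n$ and let $L$ be the fiber of $Y\to V$ through $y$. Call $v\in\QQ_{\ge0}^n$ {\em allowed} if $\gamma\cdot v\ge1$ for every monomial $t^\gamma$ that occurs in $h|_L$ for some $h\in\cI_y$. The vector $(1,\dots,1)$ is allowed. Set $w_0=1$, and assume that $t_1,\dots,t_{j-1}$ form a flag with weights $w_1,\dots,w_{j-1}$ and that $(w_1,\dots,w_{j-1},w_{j-1},\dots,w_{j-1})$ is allowed. If $j>n$, we stop. Otherwise let $w_j\le w_{j-1}$ be the least non-negative number for which $(w_1,\dots,w_{j-1},w_j,\dots,w_j)$ is allowed. If $w_j=0$, we stop.

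Suppose that $w_j>0$. Write $\gamma=(\alpha,\beta)$ with $\alpha\in\NN^{j-1}$. Then $w_j$ is the supremum of $(1-\alpha\cdot w)/|\beta|$ over the occurring monomials with $\alpha\cdot w<1$. There are finitely many such $\alpha$, so the supremum is attained at a monomial $t^\gamma$ of some $h\in\cI_y$. Renumber the last coordinates so that $\gamma_j>0$, and set $\tau=\partial_t^{\gamma-e_j}h$. Then $\tau|_L$ has weighted order at least $w_j$, so $\tau(y)=0$, while $\partial_{t_j}\tau(y)\neq0$. By Lemma~\ref{chartlem}(ii) we can replace $t_j$ by $\tau$. The formula for $\tau$ is an identity of the form \eqref{flag}. The vector $(w_1,\dots,w_{j-1},w_j,\dots,w_j)$ remains allowed, because the corresponding filtration of $\cO_{L,y}$ is generated by $t_1,\dots,t_{j-1}$ and by the maximal ideal in degree $w_j$.

The process ends with a flag $t_1,\dots,t_k$ such that $(w_1,\dots,w_k,0,\dots,0)$ is allowed. Let $\cK$ be the preimage in $\cO_y$ of the monomial filtration of $\cO_{L,y}$ with these weights. The fields of $\ft$ vanish along $L$, so $\cK$ is an $\cI$-admissible center with weights $w$. By Lemma~\ref{compare}, $y\in V(\cJ)$.
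\end{proof}

\subsubsection{The invariant}\label{invsec}
For $y\in V(\cI)$, let $\wt_y(\cI)$ be the least weight vector of an $\cI$-admissible center at $y$. Smaller vectors correspond to worse points. By Lemmas~\ref{compare} and \ref{existflag}, the minimum exists and equals the weight vector $w$ of any flag with $y\in V(\cJ)$. Furthermore, $\wt(\cI)\ge w$ near $y$, with equality exactly on $V(\cJ)$. At each point of $V(\cJ)$ the stalk of $\cJ$ is the smallest admissible center with weights $w$. In particular, it is independent of all choices, and we call it the {\em canonical center}.

\begin{lem}\label{acc}
There is no infinite strictly increasing sequence of weight vectors of flags of bounded length.
\end{lem}
\begin{proof}
By \eqref{flag}, $\sum_{i\le j}\alpha_iw_i=1$ for some $\alpha_i\in\NN$ with $\alpha_j>0$. Thus, once $w_1,\dots,w_{j-1}$ are fixed, $w_j$ is zero or has the form $c/\alpha_j$ with $c$ in a finite set. These numbers contain no infinite increasing sequence, so the entries stabilize one after another.
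\end{proof}

\subsection{Blowing up}

\subsubsection{The construction}\label{blowsec}
Assume that $\wt(\cI)$ attains its minimum $w$ on $V(\cI)$, and that the locus $S$ where it does so is nowhere dense in $Y$. By \S\ref{invsec}, $S$ is a closed analytic subset. The canonical centers at its points glue to a filtration $\cJ$ on $Y$, which is trivial outside $S$. Choose $N>0$ with all $Nw_i\in\NN$, and set
$$\cR=\bigoplus_{a\in\ZZ}\cJ_{a/N}\,s^{-a}\subseteq\cO_Y[s^{\pm1}],\qquad\widetilde Y={\rm Specan}_Y(\cR).$$
This algebra is locally generated by $s$ and the finitely many transforms of the generators of $\cJ$. The function $s$ is not a zero divisor, so $\widetilde Y$ is reduced and contains $Y\times\CC^*$ as a dense open subset. The {\em vertex} is the common zero set of the $\cJ_{a/N}s^{-a}$ with $a>0$, and $\widetilde Y_+$ denotes its complement.

The {\em blowing up} is $Y'=[\widetilde Y_+/\CC^*]$. It is the stack-theoretic Proj of $\bigoplus_{a\ge0}\cJ_{a/N}$, see \cite{Wlo-cob} and \cite{QR}. Thus $Y'$ is an orbispace, proper over $Y$, and $Y'\to Y$ is an isomorphism over $Y\setminus S$. The morphism of coarse spaces is the Proj of the direct image of this algebra, and hence is projective.

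Let $\veps=s\partial_s$ be the generator of the $\CC^*$-action. Let $\widetilde\cF$ be generated by $\veps$ and by the fields $s^{Nc}\xi$, where $c\in\frac1N\NN$ and $\xi\in\cF$ has order $\le c$ with respect to $\cJ$. Let $\widetilde\cI$ be the ideal generated by $s^{-N}\cI$. Both sheaves are equivariant. Hence, on $\widetilde Y_+$, they are the preimages of a sheaf of vector fields $\cF'$ and an ideal $\cI'$ on $Y'$. Over $Y\setminus S$ these coincide with $\cF$ and $\cI$. Any function on $Y$ killed by $\cF$ is killed by $\cF'$.

\begin{theor}\label{dropth}
In the above situation:

(i) The sheaf $\cF'$ is toral.

(ii) $\wt_{y'}(\cI')>w$ for every $y'\in V(\cI')$.
\end{theor}
\begin{proof}
We can work near a point $y\in S$. Choose a flag $t_1,\dots,t_k$ with $y\in V(\cJ)$, and a centered chart $V\times\CC^n$ in which these are the first coordinates.

(i) By (C2), every $\cJ_a$ is stable under $\ft$, under $t_i\partial_{t_i}$ for $i\le k$, and under $\partial_{t_i}$ for $i>k$. By Lemma~\ref{invlem}, it is generated by elements $t^\alpha g$, where $\alpha\in\NN^k$ and $g$ is a $\ft$-eigenfunction on $V$. Applying $\partial_t^\alpha$, we find that $g\in\cJ_{a-\alpha\cdot w}$. Therefore $\cJ$ is generated near $y$ by the $t_i$ and by finitely many eigenfunctions $g_l$ on $V$, of degrees $a_l\in\frac1N\NN$.

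Set $t'_i=s^{-Nw_i}t_i$ for $1\le i\le n$, and $g'_l=s^{-Na_l}g_l$. Let $\widetilde V$ be the closure of the image of $V\times\CC^*$ under the map $(x,s,g')$. Then $\widetilde Y$ is open in $\widetilde V\times\CC^n$, with the $t'_i$ as coordinates on $\CC^n$. If $\xi$ has order $\le c$, then
$$s^{Nc}\xi=\sum_{i\le k}s^{N(c-w_i)}\xi(t_i)\,\partial_{t'_i}+s^{Nc}\xi_0,$$
and the coefficients lie in $\cR$. Hence $\widetilde\cF$ is generated by the $\partial_{t'_i}$, by $\ft$ and by $\veps$. The fields of $\ft$ are diagonal in $(x,s,g')$. Modulo the $\partial_{t'_i}$, the field $\veps$ equals the diagonal field $s\partial_s-\sum_lNa_lg'_l\partial_{g'_l}$. So $\widetilde\cF$ is toral.

Now take a centered chart for $\widetilde\cF$ at a point of $\widetilde Y_+$. The field $\veps$ does not vanish there, but the diagonal fields do. So $\veps(z)\neq0$ at this point for one of the relative coordinates $z$. The slice $\{z=0\}$ is an \'etale chart of $Y'$, and on it $\cF'$ is the restriction of $\{\xi\in\widetilde\cF:\xi z=0\}$. This sheaf is toral.

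(ii) The fields $\xi_\mu$ in \eqref{flag} have order $\le c_\mu$ with respect to $\cJ$, and they kill $s$. Therefore
$$t'_j=(s^{Nc_1}\xi_1)\cdots(s^{Nc_p}\xi_p)(s^{-N}h),$$
and $t'_1,\dots,t'_k$ form a flag for $(\widetilde\cF,\widetilde\cI)$, with the same weights $w$ and dual fields $s^{Nw_i}\partial_i$. Let $\widetilde\cJ$ be the associated filtration. The same rescaling of words shows that, whenever $c<1$ is a sum of weights, $\widetilde\cJ$ contains $s^{-N(1-c)}\cI^{(c)}$ in degree $1-c$. Thus $V(\widetilde\cJ)$ lies in the vertex. By Lemma~\ref{compare}, every $\widetilde\cI$-admissible center at a point of $\widetilde Y_+$ has weights greater than $w$.

Locally, $\widetilde Y_+$ is the product of a chart of $Y'$ with a disc, and $\widetilde\cF$ is generated by $\cF'$ and the derivation along the disc. So an $\cI'$-admissible center on $Y'$ pulls back to an $\widetilde\cI$-admissible center with the same weights. This proves (ii).
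\end{proof}

\subsection{The toral model of a morphism}

\subsubsection{The setting}\label{setting}
Let $f\colon X\to B$ be a proper morphism of manifolds of pure dimensions $m+d$ and $m$, such that each component of $X$ maps onto a component of $B$. Let $Z\subset X$ be an snc divisor. The locus where $T_X(-\log Z)\to f^*T_B$ is not surjective has a closed analytic image in $B$, which is nowhere dense by Sard's theorem. Fix a nowhere dense closed analytic subset $\Sigma\subset B$ containing this image. Set $B^\circ=B\setminus\Sigma$ and $X^\circ=f^{-1}(B^\circ)$.

\begin{theor}\label{toralmodel}
After shrinking $B$ around a given compact subset, there exist an orbispace $\Gamma$ with a proper morphism $\Gamma\to X$, and a toral sheaf $\cG$ on $\Gamma$, such that:

(i) $\Gamma\to X$ is an isomorphism over $X^\circ$, the preimage of $X^\circ$ is dense, and the coarse space of $\Gamma$ is projective over $X$.

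(ii) $\cG$ kills the functions coming from $B$, and $\cG|_{X^\circ}=T_{X^\circ/B}(-\log Z)$.
\end{theor}
\begin{proof}
Set $Y_0=X\times B$, and let $\cF_0$ be the pullback of $T_X(-\log Z)$. This sheaf is toral and kills the functions from $B$. Let $\Gamma^\circ$ be the graph of $f|_{X^\circ}$. We construct orbispaces $Y_i$ with toral sheaves $\cF_i$, all equal to $(Y_0,\cF_0)$ over $B^\circ$. Let $\Gamma_i$ be the closure of $\Gamma^\circ$ in $Y_i$ and let $\cI_i$ be its reduced ideal. Each $\Gamma_i$ will be proper over $B$.

At a point of $\Gamma^\circ$ the ideal is generated by the $m$ functions $b_j-f^*b_j$, where the $b_j$ are coordinates on $B$. They are independent by the choice of $\Sigma$, so they form a flag with weights $\mathbf 1_m=(1,\dots,1,0,\dots)$. The adic filtration of the ideal is an admissible center with the same weights. Hence $\wt(\cI_i)=\mathbf 1_m$ on $\Gamma^\circ$, and by \S\ref{invsec} we have $\wt(\cI_i)\le\mathbf 1_m$ on all of $\Gamma_i$.

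By properness and \S\ref{invsec}, after shrinking $B$ the function $\wt(\cI_i)$ attains its minimum $w^{(i)}$. If $w^{(i)}<\mathbf 1_m$, then the locus where it does so lies over $\Sigma$. We blow it up as in \S\ref{blowsec}, obtaining $(Y_{i+1},\cF_{i+1})$. The transform $\cI'_i$ vanishes on $\Gamma^\circ$, and hence $\cI'_i\subseteq\cI_{i+1}$. Any $\cI_{i+1}$-admissible center is therefore $\cI'_i$-admissible, and Theorem~\ref{dropth} gives $w^{(i+1)}>w^{(i)}$. The lengths of the flags are bounded by $\dim Y_0$. By Lemma~\ref{acc}, the process stops with $(Y,\cF,\Gamma,\cI)$ such that $\wt(\cI)=\mathbf 1_m$ everywhere on $\Gamma$. This $\Gamma$ satisfies (i).

Let $\cG$ be the restriction to $\Gamma$ of the sheaf of fields in $\cF$ that preserve $\cI$. It satisfies (ii), and it remains to see that it is toral. At any $y\in\Gamma$ there is a flag $t_1,\dots,t_m$ with all weights $1$, and \eqref{flag} then says that $t_j\in\cI$. At the nearby points of $\Gamma^\circ$, which is smooth of codimension $m$ in a manifold, these functions generate $\cI$. So $\cF^t$ preserves $\cI$ along $\Gamma^\circ$. Since $\Gamma^\circ$ is dense in $\Gamma$ and $\cI$ is reduced, $\cF^t$ preserves $\cI$ near $y$. By \eqref{decomp}, $\cG=\cF^t|_\Gamma$. Choose a centered chart whose coordinates begin with $t_1,\dots,t_m$. Lemma~\ref{invlem} shows that $\Gamma=V'\times\CC^{n-m}$, where $V'\subseteq V$ is tangent to $\ft$. In this chart $\cG$ is generated by $\ft$ and the $\partial_{t_j}$ with $j>m$.
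\end{proof}

\section{Toroidalization and semistable reduction}\label{basesec}

\subsection{Lifting logarithmic vector fields}
The next result explains why a single modification of the base is enough.

\begin{prop}\label{liftprop}
Let $B$ be an $m$-dimensional manifold with an snc divisor $\Delta$. Let $g\colon U\to B$ be a morphism from a reduced complex space of pure dimension $m+d$, let $Z\subset U$ be a closed analytic subset, and let $\cG$ be a toral sheaf on $U$ that kills the functions from $B$. Assume that:

(a) All fibers of $g$ have dimension at most $d$.

(b) The open set $U^\circ=g^{-1}(B\setminus\Delta)$ is dense and smooth, and $Z\cap U^\circ$ is an snc divisor. On $U^\circ$ the map $T_U(-\log Z)\to g^*T_B$ is surjective with kernel $\cG$.

Then, locally on the normalization of $U$, every local section of $T_B(-\log\Delta)$ lifts to a vector field tangent to the preimage of $D=Z\cup g^{-1}(\Delta)$.
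\end{prop}
\begin{proof}
Step 1. {\em Reduction to a torus action.} Take a centered chart $V\times\CC^n$. The map $g$ factors through $V$. The set $Z\cap U^\circ$ is the locus where $\cG$ fails to span the relative tangent space, so $D$ comes from $V$ too. Replacing $d$ by $d-n$, we can assume that $n=0$.

Let $T\subseteq(\CC^*)^r$ be the torus with Lie algebra $\ft\otimes\CC$. By Lemma~\ref{invlem}, the germ $V$ is defined by eigenfunctions. A germ of an eigenfunction is a finite sum of monomials multiplied by invariant germs, so it extends to a saturated neighborhood of the origin in $\CC^r$. Thus $V$ extends to a Stein $T$-space, and $g$ extends to an invariant map. The action lifts to the normalization and fixes the points over the origin.

So we can assume that $U$ is a connected normal Stein $T$-space, and we work at a fixed point $o$. Conditions (a) and (b) hold on a relatively compact neighborhood $U_0$ of $o$. They are preserved by $T$, if we describe $Z\cap U^\circ$ in terms of $\ft$ as above. By (Q), after shrinking $U$ to a saturated neighborhood contained in $T\cdot U_0$, they hold on all of $U$. The divisor $D$ is invariant and the general orbits have dimension $d$.

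Step 2. {\em The quotient is $\QQ$-factorial.} Let $q\colon U\to W$ be the quotient, and write $g=h\circ q$. By semicontinuity, the fibers of $q$ have dimension at least $d$ at every point. Since $q$ is surjective, a fiber of $h$ of positive dimension would give a fiber of $g$ of dimension greater than $d$. So the fibers of $h$ are discrete. Also $\dim W\ge m$, since $g$ is generically a submersion. After shrinking, $h$ is therefore a finite surjection onto a polydisc in which $\Delta$ is a union of coordinate hyperplanes.

Let $w\in W^\circ=h^{-1}(B\setminus\Delta)$. The map $g$ is a submersion at any point over $w$, so $h$ has a local section through $w$. The image of this section is $m$-dimensional and $W$ is locally irreducible. Hence $h$ is a local isomorphism at $w$. Thus $W$ is a normal finite cover of the polydisc, unramified outside $\Delta$. Any such connected cover is dominated by one obtained by extracting roots of the coordinates. So $W$ is a quotient of a polydisc by a finite group, and every Weil divisor on $W$ has a multiple that is principal near $q(o)$.

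Step 3. {\em Eigenfunctions without zeros outside $D$.} The map $q\colon U^\circ\to W^\circ$ is a submersion with connected fibers. Hence the pullback to $U^\circ$ of a prime divisor of $W^\circ$ is a prime divisor. Conversely, let $E\not\subseteq D$ be an invariant prime divisor of $U$. At its general point $\ft$ spans the tangent space of the fiber of $q$. Therefore $q(E)$ is a prime divisor of $W$, and over $W^\circ$ its pullback is $E$.

Let $u\neq0$ be a holomorphic eigenfunction. The components of its divisor are invariant. Each of them meets $U_0$, so they are finite in number. Set $P=\sum_E{\rm ord}_E(u)\,q(E)$, the sum being over the components $E\not\subseteq D$. By Step~2, after shrinking there are an integer $a>0$ and a function $v$ on $W$ with divisor $aP$. Then $u^a/q^*v$ is a meromorphic eigenfunction whose divisor is supported on $D$, and its character is $a$ times that of $u$.

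The general orbits have dimension $d$, so $d$ of the coordinates of $\CC^r$ are non-zero on $U$ and have linearly independent characters. Correcting them as above, we obtain meromorphic functions $u_1,\dots,u_d$, invertible outside $D$, and fields $\theta_1,\dots,\theta_d\in\ft$ with $\theta_ju_i=\delta_{ij}u_i$.

Step 4. {\em A logarithmic coframe.} Let $\eta_1,\dots,\eta_m$ be a frame of $\Omega^1_B(\log\Delta)$. We claim that, outside an analytic subset of codimension at least two, $(U,D)$ is an snc pair and the forms
\begin{equation}\label{coframe}
g^*\eta_1,\dots,g^*\eta_m,\ \frac{du_1}{u_1},\dots,\frac{du_d}{u_d}
\end{equation}
are a frame of $\Omega^1_U(\log D)$.

First we check that the $g^*\eta_l$ are pointwise independent as logarithmic forms. On $U^\circ$ this is (b). Let $E$ be a component of $g^{-1}(\Delta)$. By (a), $E$ maps with generic rank $m-1$ to a component of $\Delta$, say $\{b_1=0\}$. At a general point of $E$, both $U$ and $D=E$ are smooth, the image lies on no other component of $\Delta$, and $g|_E$ is a submersion onto $\{b_1=0\}$. There the form $g^*(db_1/b_1)$ has non-zero residue, and the forms $g^*db_2,\dots,g^*db_m$ have independent restrictions to $E$. This proves the independence.

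The forms $du_i/u_i$ are logarithmic along $D$ by Step~3, and the fields $\theta_j$ are logarithmic because $D$ is invariant. The $\theta_j$ annihilate the $g^*\eta_l$ and are dual to the $du_i/u_i$. Hence the $m+d$ forms \eqref{coframe} are pointwise independent, as claimed.

Given $\delta\in T_B(-\log\Delta)$, define $\widetilde\delta$ by $\langle\widetilde\delta,g^*\eta_l\rangle=g^*\langle\delta,\eta_l\rangle$ and $\widetilde\delta u_i=0$. It is a logarithmic vector field lifting $\delta$ outside a subset of codimension at least two. By normality it extends to a derivation of $\cO_U$. The extension is tangent to $D$, because this holds on a dense subset of $D$.
\end{proof}

\subsection{The toroidalization theorem}

\begin{proof}[Proof of Theorem~\ref{toroidalth}]
Resolve $B$ by (R). Then apply (R) to the main part of the pullback of $X$ and to the preimage of $Z\cup X_\sing\cup f^{-1}(B_\sing)$. This reduces us to the setting of \S\ref{setting}, where we include the preimage of the original $B_\sing$ in $\Sigma$. Let $(\Gamma,\cG)$ be given by Theorem~\ref{toralmodel}.

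Apply (F) to the coarse space of $\Gamma$, and then apply (R) to the new base. We obtain a projective modification $\nu\colon B'\to B$ from a manifold and an snc divisor $\Delta'$, such that $\nu$ embeds $B'\setminus\Delta'$ into $B^\circ$. Let $\Gamma'$ be the reduced closure in $\Gamma\times_BB'$ of the part lying over $B'\setminus\Delta'$. Its charts map with finite fibers to the pullback of the flattened family. Hence the fibers of $\Gamma'\to B'$ have dimension at most $d$.

Let $V\times\CC^n$ be a toral chart of $\Gamma$. The map to $B$ factors through $V$ and is killed by $\ft$. The corresponding chart of $\Gamma'$ is $V'\times\CC^n$, where $V'\subseteq V\times B'$ is a union of components of the reduced fiber product. The fields of $\ft$, extended by zero along $B'$, are tangent to $V'$. Thus $\cG$ induces a toral sheaf on $\Gamma'$, and the charts of $\Gamma'$, with the preimage of $Z$, satisfy the assumptions of Proposition~\ref{liftprop}.

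Let $X_2$ be the coarse space of the normalization of $\Gamma'$, and let $D_2\subset X_2$ be the union of the preimages of $Z$ and $\Delta'$. The space $X_2$ is normal and projective over $X$. Over $B'\setminus\Delta'$ it coincides with $X$, and in particular $D_2$ contains its singular locus. Locally $X_2=U/G$, where $U$ is a chart of the normalization and $G$ is a finite group acting over $B'$. By Proposition~\ref{liftprop}, any local section $\delta$ of $T_{B'}(-\log\Delta')$ lifts to a field on $U$ tangent to the preimage of $D_2$. The average of this lift over $G$ is again such a lift, and it acts on $\cO_U^G$. So $\delta$ lifts locally to a field on $X_2$ tangent to $D_2$.

Finally, let $(X',D')\to(X_2,D_2)$ be the resolution (R). The above fields lift to sections of $T_{X'}(-\log D')$. Therefore $T_{X'}(-\log D')\to f'^*T_{B'}(-\log\Delta')$ is surjective, which proves (i). Assertions (ii) and (iii) hold by the construction.
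\end{proof}

\begin{rem}
In the setting of \S\ref{setting}, one can arrange that $B'\setminus\Delta'$ is all of $B^\circ$, at least if projectivity of the modifications is not required. Indeed, let $\Gamma_c$ be the coarse space of $\Gamma$. The modification given by (F) maps properly to the product of $B$ with the Douady space of $\Gamma_c$. Its image is a proper modification of $B$ which is an isomorphism over $B^\circ$, and over it the strict transform of $\Gamma_c$ has $d$-dimensional fibers. The proof uses nothing else about the flattening.
\end{rem}

\subsection{Semistable reduction}

\subsubsection{The combinatorial input}
A map of conical complexes is {\em semistable} if both complexes are regular, every cone maps onto a cone, and the corresponding maps of lattices are surjective. We use \cite[Theorem~2.7]{ALT}: for any map of conical complexes $\Sigma_X\to\Sigma_B$ there exist a projective alteration $\Sigma'_B\to\Sigma_B$ and a projective subdivision $\Sigma'_X$ of $\Sigma_X\times_{\Sigma_B}\Sigma'_B$, such that $\Sigma'_X\to\Sigma'_B$ is semistable. Here an alteration is a subdivision followed by passage to sublattices of finite index. We realize it by stacks, as in \cite{Mol} and \cite{ALT}.

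\begin{proof}[Proof of Theorem~\ref{semistableth}]
(i) After shrinking, $D'$ is a union of finitely many smooth divisors $D_i$, $i\in I$. Let $\Sigma_X\subseteq\RR^I_{\ge0}$ be the complex of coordinate cones indexed by the subsets of $I$ whose divisors meet. Define $\Sigma_B$ similarly. The multiplicities of the pullbacks of the components of $\Delta'$ define a map $\Sigma_X\to\Sigma_B$.

For a complex $\Sigma$, let $\cA(\Sigma)$ be the stack glued from the quotients of the affine toric varieties of its cones by their tori. The divisors define smooth morphisms $X'\to\cA(\Sigma_X)$ and $B'\to\cA(\Sigma_B)$, whose relative tangent bundles are the logarithmic ones. Since $f'$ is toroidal, the morphism
\begin{equation}\label{smoothmap}
X'\to B'\times_{\cA(\Sigma_B)}\cA(\Sigma_X)
\end{equation}
is smooth. Choose $\Sigma'_X\to\Sigma'_B$ as above, and set
$$\cB=B'\times_{\cA(\Sigma_B)}\cA(\Sigma'_B),\qquad\cX=X'\times_{\cA(\Sigma_X)}\cA(\Sigma'_X).$$
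Both are orbifolds, because the new complexes are regular. The assertions about properness, projectivity and the isomorphism loci are pulled back from the corresponding toric statements.

The morphism $\cX\to\cB\times_{\cA(\Sigma'_B)}\cA(\Sigma'_X)$ is a base change of \eqref{smoothmap}, so it is smooth. Each primitive generator of a ray of $\Sigma'_X$ maps to zero or to a primitive generator of a ray of $\Sigma'_B$. Hence the boundary coordinates $b_j$ of $\cB$ pull back, up to units, to products of disjoint non-empty sets of boundary coordinates of $\cX$. By smoothness, the boundary coordinates of $\cX$ and the pullbacks of the remaining coordinates of $\cB$ are part of a coordinate system. Absorbing the units, we see that $\cX\to\cB$ is semistable.

(ii) We apply Kawamata's covering construction \cite{Kaw}. If $B$ is Stein, enlarge $K$ so that it has a basis of Stein neighborhoods. If $B$ is compact and Moishezon, take $K=B$ and first replace $B$ by a projective modification that is a projective variety. In both cases the coarse space $\overline B$ of $\cB$ has a line bundle $A$, whose large powers make any given line bundle generated by finitely many sections, after shrinking.

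Let $\Delta_j$ be the boundary components of $\cB$. Locally $\cB=[U/G]$, where $G$ acts faithfully and diagonally on the equations $b_j$ of the $\Delta_j$. Let $N$ be divisible by the orders of all these groups. Then $N\Delta_j$ descends to a Cartier divisor on $\overline B$. Replacing $A$ by a power, we can assume that each $A^N(-N\Delta_j)$ is generated by finitely many sections. Choose general linear combinations $h_{j,0},\dots,h_{j,m}$ of them. By Sard's theorem, the divisors of the $h_{j,l}$ together with the $\Delta_j$ form an snc divisor on $\cB$. In particular, at each point and for each $j$, some $h_{j,l}$ does not vanish.

Let $B_1$ be the normalization of the fiber product over $\overline B$ of the cyclic covers $z^N=b_j^Nh_{j,l}$ in $A$. Its local rings contain all $b_j$, and these generate the field of meromorphic germs on $U$ over that of $U/G$. Therefore $B_1$ is locally obtained from $U$ by extracting $N$-th roots of the $h_{j,l}$ that vanish at the given point. So $B_1$ is smooth. The local maps to $U$ glue to a morphism $B_1\to\cB$, because $B_1$ is normal and $\cB$ is separated and generically a space.

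Since $\cX\to\cB$ is representable, $X_1=\cX\times_\cB B_1$ is a complex space. The base change only extracts roots of coordinates of $\cB$ other than the $b_j$. By the local description in (i), $X_1$ is smooth and $X_1\to B_1$ is semistable.
\end{proof}

\subsubsection{Necessity of orbifolds}
A compact complex manifold may have too few ramified covers for multiple fibers to be removed.

\begin{exam}\label{noalteration}
Let $A$ be a two-dimensional compact complex torus that contains no curves. Let $B$ be its blowing up at a point, $E$ the exceptional curve, and $\sigma$ the canonical section of $L=\cO_B(E)$. Consider the manifold
$$P=\{(b,\ell,z):\ b\in B,\ 0\neq\ell\in L_b,\ z\in\CC,\ \sigma(b)=z^2\ell\}.$$
The automorphism $(b,\ell,z)\mapsto(b,\ell/4,2z)$ generates a free, properly discontinuous and cocompact action of $\ZZ$. The quotient $X$ is a compact threefold. The morphism $f\colon X\to B$ has elliptic curves as general fibers, and $f^*E$ is twice a smooth divisor.

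Let $B_1\to B$ be any alteration with $B_1$ normal and connected. The finite part of the Stein factorization of $B_1\to A$ is \'etale by purity, because $A$ contains no curves. So $B_1$ is a modification of an \'etale cover of $B$. Hence $B_1\to B$ is a local isomorphism at some point $b_1$ lying over $E$.

Suppose that a modification $X_1$ of the main part of $X\times_BB_1$ is semistable over $B_1$. Then $X_1\to B_1$ is a submersion at some point over $b_1$. But a local equation of $E$ pulls back to a square times a unit on $X$, and hence on $X_1$, so its differential vanishes at that point. This is a contradiction.
\end{exam}

\end{document}
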